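\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,enumerate,hyperref}
\usepackage[a4paper,vmargin={2cm,3cm},includehead]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}

\begin{document}

\title{The threshold for popular polynomial differences is exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

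\begin{abstract}
Let $p_1,\ldots,p_\ell$ be jointly intersective integer polynomials of distinct degrees. We show that for all commuting measure preserving transformations and every set $A$, the inequality
$\mu(A\cap T_1^{-p_1(n)}A\cap\cdots\cap T_\ell^{-p_\ell(n)}A)\geq\mu(A)^{\ell+1}-\eps$
holds for some nondegenerate $n\leq\exp(\eps^{-C})$, and that for $\ell\geq2$ it can fail for all nondegenerate $n\leq \exp(c/\eps)$. For the corresponding configurations in $\Z^D$ this determines, up to the exponent and apart from short one-dimensional patterns, the threshold for popular differences, a problem raised by Peluse, Prendiville, and Shao. The upper bound removes an exponential from a theorem of Shao and Wang and gives polylogarithmic bounds in the multidimensional polynomial Szemer\'edi theorem for all such polynomials. We also show that the exponent $C$ must grow with the degree. The proof combines degree lowering with a new inequality for several unrelated filtrations.
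\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Introduction}
By the theorem of Bergelson and Leibman~\cite{BL96}, dense subsets of $\Z^D$ contain configurations
\begin{equation}\label{E:pattern}
x,\quad x+p_1(n)v_1,\quad\ldots,\quad x+p_\ell(n)v_\ell
\end{equation}
with $n\neq 0$, whenever $v_1,\ldots,v_\ell\in\Z^D$ and $p_1,\ldots,p_\ell\in\Z[t]$ vanish at $0$. For linearly independent polynomials, some value of $n$ occurs almost as often as it would in a random set. In ergodic terms, for all commuting measure preserving transformations $T_1,\ldots,T_\ell$, every set $A$, and every $\eps>0$, there are infinitely many $n$ with
\begin{equation}\label{E:Khintchine}
\mu(A\cap T_1^{-p_1(n)}A\cap\cdots\cap T_\ell^{-p_\ell(n)}A)\geq\mu(A)^{\ell+1}-\eps.
\end{equation}
This was proved in \cite{FKr06} for a single transformation, in \cite{CFH11} for monomials, and in \cite{FKu25} in general. We are interested in how long one has to wait for such an $n$, and in the following finitary form of this question.

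\begin{definition}
An integer $n$ is \emph{nondegenerate} if the points \eqref{E:pattern} are distinct. It is \emph{$\eps$-popular} for a set $A\subset[N]^D$ of size $\alpha N^D$ if all these points lie in $A$ for at least $(\alpha^{\ell+1}-\eps)N^D$ values of $x$. The \emph{threshold} $N(\eps)$ is the least integer such that for $N\geq N(\eps)$ every subset of $[N]^D$ has a nondegenerate $\eps$-popular $n$.
\end{definition}

For $\ell=D=1$, Lyall and Magyar~\cite{LM13} gave a double exponential bound for $N(\eps)$. Peluse, Prendiville, and Shao~\cite{PPS24} proved that $N(\eps)\leq\exp(\eps^{-C})$ for the pair $n,n^2$ in dimensions one and two. They raised the problem of determining the correct bound in results of this type, and they proposed bounding the density of sets that lack \eqref{E:pattern} when the degrees are distinct. For general polynomials with distinct degrees and zero constant terms, the best bound we know of is
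$$
N(\eps)\leq\exp(\exp(\eps^{-C})),
$$
proved by Shao and Wang~\cite{SW25} for $D=1$. For monomials, Guo, Miao, and Zhan~\cite{GMZ26} obtained a single exponential bound in every dimension, with the number of configurations estimated up to a constant factor.

We prove that
$$
N(\eps)\leq\exp(\eps^{-C})
$$
for all jointly intersective polynomials of distinct degrees, in every dimension. We also prove that
$$
N(\eps)\geq\exp(c/\eps)
$$
if $\ell\geq3$, or if $\ell=2$ and $D\geq2$. In these cases the threshold is therefore $\exp(\eps^{-\Theta(1)})$. We do not determine the best exponent, but we show that it is unbounded as the polynomials vary, already in the ergodic problem with $\ell=2$.

The source of the second exponential is the following. To remove obstructions modulo $q$, one restricts $n$ to multiples of $q$. For monomials this only rescales the problem. For other polynomials it uncovers new obstructions modulo a power of $q$; for instance, $0,n,2n+n^d$ becomes an arithmetic progression modulo $q^d$. So each round of an iteration raises the modulus to a power, and an energy increment argument needs $\eps^{-O(1)}$ rounds. In Section~\ref{S:Filtrations} we prove an inequality which shows that $O(\log(1/\eps))$ rounds are enough, and that they can be chosen without looking at the set. In Sections~\ref{S:Preparation} and~\ref{S:Characteristic} we identify the obstructions in each round, using the degree lowering method of Peluse and Prendiville~\cite{Pe19,PP24} and a theorem of Kravitz, Kuca, and Leng~\cite{KKL}. The upper bounds are deduced in Section~\ref{S:Upper}, and the lower bounds are proved in Section~\ref{S:Lower}.

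\subsection{Definitions and notation}
We write $[N]:=\{1,\ldots,N\}$, $\T:=\R/\Z$, and $e(t):=e^{2\pi it}$. The average over a finite set $I$ is $\E_{n\in I}$. A function is \emph{$1$-bounded} if its modulus is at most $1$. A \emph{system} $(X,\mu,T_1,\ldots,T_\ell)$ is a probability space with commuting invertible measure preserving transformations, and $Tf$ stands for $f\circ T$.

Throughout, $p_1,\ldots,p_\ell\in\Z[t]$ have degrees $1\leq d_1<\cdots<d_\ell$, we put $p_0:=0$, and $v_1,\ldots,v_\ell\in\Z^D$ are non-zero. Constants may depend on these data. The polynomials are \emph{jointly intersective} if they have a common root modulo every positive integer. In ergodic statements, $n$ is \emph{nondegenerate} if $p_0(n),\ldots,p_\ell(n)$ are distinct. In either setting only finitely many $n$ are degenerate.

\subsection{Upper bounds}
Our main result produces one averaging scheme that works for all systems.

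\begin{theorem}\label{T:Main}
Let $p_1,\ldots,p_\ell$ be jointly intersective and have distinct positive degrees. There exists $C>0$ such that for every $\eps\in(0,1/2)$ and every $N\geq\exp(\eps^{-C})$ there is a probability measure $w$ on $[N]$, with $\max_nw(n)\leq\exp(\eps^{-C})/N$, that has the following property. For every system $(X,\mu,T_1,\ldots,T_\ell)$ and every measurable $f\colon X\to[0,1]$,
$$
\sum_{n\in[N]}w(n)\int f\cdot T_1^{p_1(n)}f\cdots T_\ell^{p_\ell(n)}f\,d\mu\geq\Big(\int f\,d\mu\Big)^{\ell+1}-\eps.
$$
\end{theorem}

In the next two statements the polynomials are as in Theorem~\ref{T:Main}.

\begin{corollary}\label{C:Ergodic}
There exists $C>0$ such that for every system, every set $A$, every $\eps\in(0,1/2)$, and every $N\geq\exp(\eps^{-C})$, inequality \eqref{E:Khintchine} holds for at least $N\exp(-\eps^{-C})$ values of $n\in[N]$.
\end{corollary}

\begin{corollary}\label{C:Popular}
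There exist $C,c>0$ such that $N(\eps)\leq\exp(\eps^{-C})$ for every $\eps\in(0,1/2)$, and such that every subset of $[N]^D$ without a nondegenerate configuration \eqref{E:pattern} has size $O(N^D(\log N)^{-c})$.
\end{corollary}

\begin{remarks}
$\bullet$ Rotations on finite cyclic groups show that joint intersectivity is necessary.

$\bullet$ The density bound was known for $D=1$ and zero constant terms \cite{SW25}, and for monomials \cite{GMZ26,PPS24}. For $\ell=1$ a power saving is known \cite{OAI26}.

$\bullet$ For $\ell=1$ the bound on $N(\eps)$ was anticipated in \cite{PPS24}.
\end{remarks}

\subsection{Lower bounds}
The remaining exponential cannot be removed.

\begin{theorem}\label{T:Lower}
Let $\ell\geq2$. There exists $c>0$ such that the following hold for all sufficiently small $\eps>0$.
\begin{enumerate}[(i)]
\item There are a system with $T_1=\cdots=T_\ell$ and a set $A$ of measure $1/2$ such that \eqref{E:Khintchine} fails for every nondegenerate $n$ with $|n|\leq\exp(c/\eps)$.
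\item If $(\ell,D)\neq(2,1)$, then $N(\eps)\geq\exp(c/\eps)$.
\end{enumerate}
\end{theorem}

In particular, the bound of \cite{PPS24} for the configuration $(x,y)$, $(x+n,y)$, $(x,y+n^2)$ has the correct shape. The last result shows that the exponent in Theorem~\ref{T:Main} has to depend on the degrees.

\begin{theorem}\label{T:Exponent}
There is an absolute constant $c>0$ with the following property. Let $d\geq5$ with $d\equiv1\pmod4$, let $p_1(n)=n$ and $p_2(n)=2n+n^d$, and let $0<\eps<c$. Then there are a system with $T_1=T_2$ and a set $A$ of measure $1/2$ such that \eqref{E:Khintchine} fails whenever $1\leq|n|\leq\exp(\eps^{-c\log d})$.
\end{theorem}

\subsection{Open problems}
The inequality of Section~\ref{S:Filtrations} does not involve polynomials, but the argument of Section~\ref{S:Characteristic} uses distinct degrees in an essential way.

\begin{problem}
Does Corollary~\ref{C:Popular} hold for all linearly independent, jointly intersective polynomials?
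\end{problem}

\begin{problem}
Is $N(\eps)\leq\exp(C/\eps)$ for the pair $n,n^2$?
\end{problem}

\section{An inequality for several filtrations}\label{S:Filtrations}

\subsection{Goal}
An inequality of Chu~\cite{Ch11} states that $\int f\prod_{j=1}^\ell\E(f|\CB_j)\,d\mu\geq(\int f\,d\mu)^{\ell+1}$ for $f\geq0$ and arbitrary $\sigma$-algebras $\CB_j$. We need a version in which the conditional expectations have been rearranged, in an unknown way, inside the atoms of coarser partitions. A single such integral can vanish, but a geometrically weighted sum along filtrations cannot be small. On finite sets we identify partitions with $\sigma$-algebras.

\begin{proposition}\label{P:Filtrations}
Let $\ell\in\N$ and $\kappa:=1-(24/25)^{2/(2\ell+1)}$. Let $\mu$ be the uniform probability measure on a finite set $X$, and let $f\colon X\to[0,1]$. For $j\in[\ell]$ let $\CB_{j,0}\subset\cdots\subset\CB_{j,J}$ be $\sigma$-algebras and $F_{j,t}:=\E(f|\CB_{j,t})$. For $0\leq t<J$ let $h_{j,t}\geq0$ be $\CB_{j,t+1}$-measurable and satisfy
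\begin{equation}\label{E:h}
\E(h_{j,t}|\CB_{j,t})=F_{j,t},\qquad
\E\big(\sqrt{h_{j,t}}\,\big|\CB_{j,t}\big)\geq\E\big(\sqrt{F_{j,t+1}}\,\big|\CB_{j,t}\big).
\end{equation}
Then
$$
\sum_{t=0}^{J-1}\kappa(1-\kappa)^t\int f\prod_{j=1}^\ell h_{j,t}\,d\mu\geq\Big(\int f\,d\mu\Big)^{\ell+1}-(1-\kappa)^J.
$$
\end{proposition}

\subsection{Proof strategy}
The structure found in earlier rounds increases the count, and this gain pays for the error in the next round. This principle gives the logarithmic tower height for popular three-term progressions in the work of Fox, Pham, and Zhao~\cite{FP21,FPZ23}, where the gain is the third moment of one conditional expectation. Here we have $\ell$ unrelated filtrations, and we argue point by point. Call a round bad at $x$ if some $h_{j,t}(x)$ is much smaller than $F_{j,t}(x)$. Working with one filtration at a time, we show that each bad round earns a constant factor in all later rounds. H\"older's inequality then combines the $\ell$ estimates.

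We may assume that $\alpha:=\int f\,d\mu>0$. We put $\lambda:=25/24$, $\pi_t:=\kappa(1-\kappa)^t$ for $t<J$, and $\pi_J:=(1-\kappa)^J$. Then
$$
\sum_{t=0}^J\pi_t=1,\qquad \kappa\leq\frac1{31},\qquad \lambda^{2/(2\ell+1)}=\frac1{1-\kappa}.
$$

\subsection{Step 1} (One filtration)
We fix $j$ and omit it from the notation. For $t<J$ let $Z_t:=\{h_t<F_t/4\}$, and put $Z_J:=\emptyset$ and $h_J:=F_J$. For $0\leq t\leq J$ let
$$
b_t:=\sum_{s<t}\one_{Z_s},\qquad
Y_t:=\begin{cases}\lambda^{b_t}h_t^{-1/2}&\text{on }\{F_t>0\}\setminus Z_t,\\0&\text{elsewhere.}\end{cases}
$$
Note that $b_t$ is $\CB_t$-measurable. We claim that
\begin{equation}\label{E:Y}
\sum_{t=0}^J\pi_t\int fY_t\,d\mu\leq\sqrt\alpha.
\end{equation}

Let $t<J$. Fix an atom of $\CB_t$ on which $F_t>0$, and write $\E_t$ for the average over it. On this atom put
$$
u:=\sqrt{h_t/F_t}-1,\qquad v:=\sqrt{F_{t+1}/F_t}-1,\qquad D_t:=-\E_tv.
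$$
We have $\E_t(1+u)^2=\E_t(1+v)^2=1$, so \eqref{E:h} gives
$$
\E_tv^2=2D_t,\qquad \E_tu^2=-2\,\E_tu\leq2D_t.
$$
On $Z_t$ we have $u<-1/2$, hence $\E_t\one_{Z_t}\leq8D_t$. By the Cauchy-Schwarz inequality, $\E_t((1+v)\one_{Z_t})\leq8D_t+4D_t$. Therefore
\begin{equation}\label{E:one}
\E_t\big((1+v)\lambda^{\one_{Z_t}}\big)\leq1-D_t+\frac{12D_t}{24}=1-\frac{D_t}2.
\end{equation}
Next, let $g:=1/(1+u)$ outside $Z_t$ and $g:=0$ on $Z_t$. In both cases
$$
|g-1|\leq\min(1,2|u|),\qquad g-1\leq-u+2u^2.
$$
Consequently
\begin{equation}\label{E:two}
\begin{split}
\E_t\big((1+v)^2g\big)&=1+\E_t(g-1)+\E_t\big((2v+v^2)(g-1)\big)\\
&\leq1+5D_t+4\,\E_t|uv|+\E_tv^2\leq1+15D_t.
\end{split}
\end{equation}

On the atoms where $F_t=0$ we have $f=F_{t+1}=0$, and we put $D_t:=0$. Let
$$
a_t:=\int\lambda^{b_t}\sqrt{F_t}\,d\mu,\qquad e_t:=\int\lambda^{b_t}\sqrt{F_t}\,D_t\,d\mu\geq0.
$$
By \eqref{E:one} we have $a_t-a_{t+1}\geq e_t/2$. Since $Y_t$ is $\CB_{t+1}$-measurable, \eqref{E:two} gives
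$$
\int fY_t\,d\mu=\int F_{t+1}Y_t\,d\mu\leq a_t+15e_t\leq a_t+30(a_t-a_{t+1}),\qquad t<J.
$$
Also $\int fY_J\,d\mu=a_J$. Summing by parts, we bound the left side of \eqref{E:Y} by
$$
a_0-\sum_{t<J}(1-\kappa)^t(1-31\kappa)(a_t-a_{t+1})\leq a_0=\int\sqrt{F_0}\,d\mu\leq\sqrt\alpha.
$$

\subsection{Step 2} (Proof of Proposition~\ref{P:Filtrations})
We restore the index $j$. Let $\nu$ be the probability measure $\pi\times(\alpha^{-1}f\mu)$ on $\{0,\ldots,J\}\times X$, and view $h_j,b_j,Y_j$ as functions on this space. Let $G$ be the set of pairs $(t,x)$ such that $x\notin Z_{j,t}$ for every $j$. Where $f>0$ all the $F_{j,t}$ are positive, so $\nu$-almost everywhere
$$
\one_G\,(1-\kappa)^{-\sum_jb_j}=\Big(\prod_jh_j\Big)^{\frac1{2\ell+1}}\prod_jY_j^{\frac2{2\ell+1}}.
$$
Fix $x$, and let $t_0<\cdots<t_m=J$ be the values of $t$ with $(t,x)\in G$. Exactly $t_i-i$ values below $t_i$ are missing from this list, so $\sum_jb_{j,t_i}(x)\geq t_i-i$. The sum of the left side against $\pi$ is therefore at least
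$$
\sum_{i<m}\kappa(1-\kappa)^i+(1-\kappa)^m=1.
$$
By \eqref{E:Y} we have $\int Y_j\,d\nu\leq\alpha^{-1/2}$. H\"older's inequality now gives
$$
1\leq\int\prod_jh_j\,d\nu\cdot\prod_j\Big(\int Y_j\,d\nu\Big)^2\leq\alpha^{-\ell-1}\sum_{t=0}^J\pi_t\int f\prod_jh_{j,t}\,d\mu.
$$
The term $t=J$ of the last sum is at most $(1-\kappa)^J$. This proves Proposition~\ref{P:Filtrations}.

\section{Preparation for degree lowering}\label{S:Preparation}

\subsection{A finite model}\label{SS:Model}
For $M\in\N$ let
$$
X_M:=\prod_{j=1}^\ell\Z/M^{d_j}\Z,
$$
let $\mu$ be the uniform probability measure, and let $T_j$ add $1$ to the $j$-th coordinate. We regard the coordinate $x_j$ as an integer in $[0,M^{d_j})$. If $q^2\mid M$, we cut this range into $q$ intervals of equal length and define a partition $\CB_j(q)$ of $X_M$ as follows. Two points lie in the same atom if their $j$-th coordinates lie in the same interval and are congruent modulo $q$, and their other coordinates agree. If $q\mid q'$, then $\CB_j(q)\subset\CB_j(q')$.

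In this section and the next one we assume that
\begin{equation}\label{E:standing}
\begin{gathered}
0<\delta<1/2,\qquad Q\in\N\text{ is divisible by all positive integers up to }\delta^{-C_0},\\
M=Q^K\text{ for an integer }K\geq C_0.
\end{gathered}
\end{equation}
We call a quantity \emph{large} if it is at least $\delta^C$, and a positive integer \emph{bounded} if it is at most $C$. Here $C$ may depend on the polynomials and on the constants of the same kind in the hypotheses, but not on $C_0,\delta,Q,K$. Each statement is asserted for $C_0$ sufficiently big in terms of these constants. The argument has a bounded number of steps, so one value of $C_0$ serves for all of them. In particular, errors of size $O(1/Q)$ do not affect largeness, and the leading coefficients of the $p_j$ divide $Q$.

\begin{definition}
Let $j\in[\ell]$ and let $k$ be bounded. We write $\Pi_{j,k}f:=\E(f|\CB_j(Q^k))$.
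\begin{enumerate}[(i)]
\item An integer $v$ is \emph{$(j,k)$-short} if $Q^k\mid v$ and $|v|\leq M^{d_j}/Q^{k+1}$.
\item A point $\theta\in\T$ is \emph{$(j,k)$-major} if it lies within $Q^k/M^{d_j}$ of a multiple of $Q^{-k}$.
\item An arithmetic progression $I\subset[M]$ has \emph{level $k$} if its common difference divides $Q^k$ and $|I|\geq M/Q^k$.
\end{enumerate}
\end{definition}

The following facts are immediate from the definitions.
\begin{enumerate}
\item[(F1)] There is a set of measure at most $2/Q$, depending only on $j$ and $k$, such that for $x$ outside it and every $(j,k)$-short $v$, the point $T_j^vx$ lies in the same atom of $\CB_j(Q^k)$ as $x$ and has $j$-th coordinate $x_j+v$.
\item[(F2)] If $\theta$ is $(j,k)$-major and $v$ is $(j,k)$-short, then $|e(v\theta)-1|\leq2\pi/Q$. In particular, $e(\theta x_j)$ varies by at most $2\pi/Q$ on each atom of $\CB_j(Q^{k+1})$.
\end{enumerate}

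\begin{lemma}\label{L:Split}
Let $I$ have bounded level and let $k$ be bounded. Then $I$ can be partitioned into progressions $I'$ of bounded level such that $p_j(n)-p_j(n')$ is $(j,k)$-short for all $n,n'\in I'$ and $j\in[\ell]$.
\end{lemma}
\begin{proof}
After increasing $k$ we may assume that $I$ has level $k$. Every residue class modulo $Q^k$ that meets $I$ contains at least $M/Q^{2k}$ of its terms. We cut these into runs of between $L$ and $2L$ terms, where $L:=M/Q^{2k+2}$. In one run, $Q^k\mid n-n'$ and $|n-n'|\leq2M/Q^{k+2}$. Hence $p_j(n)-p_j(n')$ is a multiple of $Q^k$ of size $O(M^{d_j}/Q^{k+2})$.
\end{proof}

\subsection{Weyl-type estimates}
\begin{lemma}\label{L:Weyl}
If $I$ has bounded level and $|\E_{n\in I}\,e(\sum_{j=1}^\ell\theta_jp_j(n))|$ is large, then there is a bounded $k$ such that $\theta_j$ is $(j,k)$-major for every $j$.
\end{lemma}
\begin{proof}
Lift the $\theta_j$ to $\R$ and write $I=\{n_0+an\colon n\in[L]\}$, so that $|n_0|\leq M$. Let $\beta_i$ be the coefficient of $n^i$ in $\sum_j\theta_jp_j(n_0+an)$. Weyl's inequality \cite[Lemma~1.1.16]{Ta12} gives a positive integer $q\leq\delta^{-O(1)}$ such that $q\beta_i$ is within $\delta^{-O(1)}L^{-i}$ of an integer for $1\leq i\leq d_\ell$. Since $q\mid Q$,
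$$
\beta_i\in Q^{-1}\Z+O(Q^{O(1)}M^{-i}).
$$
If $c_j$ is the leading coefficient of $p_j$, then
$$
\beta_{d_j}=a^{d_j}\Big(c_j\theta_j+\sum_{i>j}c_{i,j}\theta_i\Big)
$$
with integers $c_{i,j}=O(M^{d_i-d_j})$. The integer $a^{d_j}c_j$ divides a bounded power of $Q$. The claim follows for $j=\ell,\ell-1,\ldots,1$ in turn.
\end{proof}

\subsection{Box averages}
For $h,h'\in\Z^s$ and $\omega\in\{0,1\}^s$, let $h^\omega$ have $i$-th coordinate $h_i$ if $\omega_i=0$ and $h_i'$ if $\omega_i=1$. We write $|h|:=h_1+\cdots+h_s$, and $\CC$ for complex conjugation. Fix $m\in[\ell]$ and let $T:=T_m$. For finite sets $H_1,\ldots,H_s\subset\Z$ put
$$
\Delta_{h,h'}f:=\prod_{\omega\in\{0,1\}^s}\CC^{|\omega|}T^{|h^\omega|}f,\qquad
U(f;H_1,\ldots,H_s):=\E_{h,h'\in H_1\times\cdots\times H_s}\int\Delta_{h,h'}f\,d\mu.
$$
This is symmetric in the sets $H_i$. We have $U(f;H)=\norm{\E_{v\in H}T^vf}_2^2$, and for $0\leq r<s$,
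\begin{equation}\label{E:recursion}
U(f;H_1,\ldots,H_s)=\E_{h,h'\in H_1\times\cdots\times H_r}U(\Delta_{h,h'}f;H_{r+1},\ldots,H_s).
\end{equation}
We abbreviate
$$
H(k):=Q^k\cdot[M^{d_m}/Q^{2k}],\qquad U_{s,k}(f):=U(f;\underbrace{H(k),\ldots,H(k)}_{s}).
$$
The elements of $H(k+1)$ are $(m,k)$-short.

\begin{lemma}\label{L:Box}
Let $f$ be $1$-bounded and let $s,k$ be bounded.
\begin{enumerate}[(i)]
\item Suppose that $H_i$ is a progression with common difference $b>0$, and that $H'$ consists of multiples of $b$ of size at most $b|H_i|/Q$. Then replacing $H_i$ by $H'$ decreases $U(f;H_1,\ldots,H_s)$ by at most $O(1/Q)$. This applies to $H_i=H(k)$ and $H'=H(k')$ with $k'>k$.
\item $\norm{\Pi_{m,k}f}_2^4\leq U_{1,k+1}(f)+O(1/Q)$.
\item $U_{1,k}(f)\leq\norm{\Pi_{m,k+1}f}_1+O(1/Q)$.
\item $U_{2,k}(f)\leq4\int\sup_{\theta\in\T}\big|\Pi_{m,k+1}\big(f\cdot e(\theta x_m)\big)\big|\,d\mu+O(1/Q)$.
\end{enumerate}
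\end{lemma}
\begin{proof}
$(i)$ By symmetry and \eqref{E:recursion} we may assume that $s=1$. The claim then follows from
$$
\E_{v\in H_1}T^vf=\E_{v\in H_1}T^v\big(\E_{v'\in H'}T^{v'}f\big)+O(1/Q).
$$

$(ii)$ For $u:=\Pi_{m,k}f$, fact (F1) gives $\norm u_2^2=\langle f,u\rangle=\langle\E_{v\in H(k+1)}T^vf,u\rangle+O(1/Q)$.

$(iii)$ and $(iv)$ Let $L:=|H(k)|$. Each of the sets $\{T^{Q^ki}x\colon i\in[L]\}$ and $\{T^{Q^ki}x\colon i\in[2L]\}$ is a union of atoms of $\CB_m(Q^{k+1})$, apart from a proportion $O(1/Q)$ of its points. On each such atom $i$ is an affine function of the $m$-th coordinate. The triangle inequality and integration over $x$ give $(iii)$, and also
\begin{equation}\label{E:window}
\int\sup_\theta\big|\E_{i\in[2L]}f(T^{Q^ki}x)e(\theta i)\big|\,d\mu\leq\int\sup_\theta\big|\Pi_{m,k+1}\big(f\cdot e(\theta x_m)\big)\big|\,d\mu+O(1/Q).
\end{equation}
Let $W_x$ be the matrix with entries $L^{-1}f(T^{Q^k(i+i')}x)$, where $i,i'\in[L]$. Then $U_{2,k}(f)=\int\operatorname{tr}((W_xW_x^*)^2)\,d\mu$. The Hilbert-Schmidt norm of $W_x$ is at most $1$, so this trace is at most the square of the operator norm. By Plancherel's theorem, the operator norm is at most twice the integrand on the left of \eqref{E:window}. This proves $(iv)$.
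\end{proof}

Let $H\subset\Z$ be finite and $r\geq0$. We say that a family $(b_h)_{h\in H^r}$ of functions on a finite probability space is \emph{of lower order} if it is a product (empty if $r=0$) of $1$-bounded families, each of which is independent of one of $h_1,\ldots,h_r$. For such a family and arbitrary functions $g_h$ we have the Gowers-Cauchy-Schwarz inequality
\begin{equation}\label{E:GCS}
\Big|\E_{h\in H^r}\int g_hb_h\Big|^{2^r}\leq\Big|\E_{h,h'\in H^r}\int\prod_{\omega\in\{0,1\}^r}\CC^{|\omega|}g_{h^\omega}\Big|.
\end{equation}
It follows by applying the Cauchy-Schwarz inequality once in each variable at every point of the space, and then Jensen's inequality.

\subsection{Control by box averages}
The one deep result that we quote is the following case of \cite[Theorem~1.6]{KKL}. It matters that the constants do not depend on $V$.

\begin{theorem}[Kravitz-Kuca-Leng]\label{T:KKL}
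Let $d,r,D\in\N$. There exist $t\in\N$ and $C>0$, depending only on $d,r,D$, with the following property. Let $P_0=0$, and let $P_1,\ldots,P_r$ be polynomials of degree at most $d$ with coefficients in $\Z^D\cap[-V,V]^D$, such that all differences $P_i-P_j$ with $i\neq j$ are non-constant. Let $b_jn^{e_j}$ be the leading term of $P_r-P_j$. Suppose that $C\eta^{-C}\leq L\leq(N/V)^{1/d}$, that $g_0,\ldots,g_r$ are $1$-bounded functions on $\Z^D$ supported on $[N]^D$, and that
$$
\Big|\sum_{x\in\Z^D}\E_{n\in[L]}\prod_{j=0}^rg_j(x+P_j(n))\Big|\geq\eta N^D.
$$
Then
$$
\sum_{x\in\Z^D}\E_{h,h'\in H_1\times\cdots\times H_{rt}}\prod_{\omega\in\{0,1\}^{rt}}\CC^{|\omega|}g_r(x+|h^\omega|)\geq C^{-1}\eta^CN^D,
$$
where the list $H_1,\ldots,H_{rt}$ contains each of the sets $b_j\cdot\{-L^{e_j},\ldots,L^{e_j}\}$, $0\leq j<r$, exactly $t$ times.
\end{theorem}

\section{Characteristic partitions}\label{S:Characteristic}

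\subsection{Goal}
In this section we prove the following result about the finite model. Joint intersectivity is not needed here.

\begin{proposition}\label{P:Characteristic}
There exist $B,C_0\in\N$, depending only on the polynomials, such that under \eqref{E:standing}, for every progression $I$ of level $4$ and all $1$-bounded $f_1,\ldots,f_\ell$ on $X_M$,
$$
\Big\Vert\E_{n\in I}\prod_{j=1}^\ell T_j^{p_j(n)}f_j-\E_{n\in I}\prod_{j=1}^\ell T_j^{p_j(n)}\Pi_{j,B}f_j\Big\Vert_1\leq\delta.
$$
\end{proposition}

The point is that $Q$ may be arbitrarily big in terms of $\delta$, and still no primes other than those dividing $Q$ enter. For averages over a full interval, an inverse theorem of this kind is proved in \cite{KMPWW}. For a single transformation, versions that are uniform in the modulus are proved in \cite{Pe20,SW25}.

\subsection{Proof strategy}
We remove the functions one at a time, starting with the one of highest degree. This is the degree lowering scheme of \cite{Pe19,Pe20,PP24}; see \cite{Fr23} for its ergodic form. As in \cite{KMPWW,Ku24}, the induction carries phases that depend on the point. The possibility of losing bounded powers of $Q$ lets us pass to subprogressions freely.

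For $0\leq m\leq\ell$, a set $Y\subset X_M$, a progression $I$, $1$-bounded functions $f_1,\ldots,f_m$, and a tuple $\phi=(\phi_{m+1},\ldots,\phi_\ell)$ of functions $X_M\to\T$, let
$$
\Lambda_m(Y,I;f_1,\ldots,f_m;\phi):=\int_Y\Big|\E_{n\in I}\prod_{j=1}^mT_j^{p_j(n)}f_j\cdot e\Big(\sum_{j>m}\phi_jp_j(n)\Big)\Big|\,d\mu.
$$
We consider two properties. The hypothesis of both is that $I$ has bounded level and this quantity is large.
\begin{enumerate}
\item[$(P_m)$] There are a bounded $k$ and a point $x\in Y$ such that $\phi_j(x)$ is $(j,k)$-major for every $j>m$.
\item[$(R_m)$] There is $I'$ of bounded level such that $\Lambda_{m-1}(Y,I';f_1,\ldots,f_{m-1};(0,\phi))$ is large.
\end{enumerate}
Lemma~\ref{L:Weyl} gives $(P_0)$, and $(R_m)$ and $(P_{m-1})$ together give $(P_m)$. In Steps 1--3 we fix $m\in[\ell]$ and show that $(P_{m-1})$ implies $(R_m)$. It follows that $(R_m)$ holds for every $m\in[\ell]$. In these steps $T=T_m$, and box averages refer to this transformation.

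\subsection{Step 1} (Seminorm estimates)
Choose a $1$-bounded function $f_0$, supported on $Y$, such that
\begin{equation}\label{E:linearize}
\Lambda_m(Y,I;f_1,\ldots,f_m;\phi)=\E_{n\in I}\int G_n\cdot T^{p_m(n)}f_m\,d\mu=\int Ff_m\,d\mu,
\end{equation}
where
\begin{equation}\label{E:dual}
G_n:=f_0\cdot\prod_{1\leq j<m}T_j^{p_j(n)}f_j\cdot e\Big(\sum_{j>m}\phi_jp_j(n)\Big),\qquad F:=\E_{n\in I}T^{-p_m(n)}G_n.
\end{equation}

\begin{lemma}\label{L:Seminorm}
If $I$ has bounded level and \eqref{E:linearize} is large, then $U_{s,k}(f_m)$ and $U_{s,k}(F)$ are large for some bounded $s,k$.
\end{lemma}
\begin{proof}
Write $I=\{n_0+an\colon n\in[L]\}$, put $d:=d_\ell$, and regard functions on $X_M$ as periodic functions on $\Z^\ell$. Lift the $\phi_j$ to real valued functions. The forms $(z+in)^r$, $0\leq i\leq r$, span the homogeneous polynomials of degree $r$ in $z,n$. Hence for every $x$ there are real polynomials $\psi_{0,x},\ldots,\psi_{d,x}$ such that
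$$
\sum_{j>m}\phi_j(x)p_j(n_0+an)=\sum_{i=0}^d\psi_{i,x}(z+in),\qquad z,n\in\Z.
$$
We work in $\Z^{\ell+1}$, with points $(x,z)$ and standard basis $\mathbf e_1,\ldots,\mathbf e_{\ell+1}$. To the zero polynomial we attach the function $f_0(x)e(\psi_{0,x}(z))$. To $in\,\mathbf e_{\ell+1}$ we attach $e(\psi_{i,x}(z))$, for $i\in[d]$. To $p_j(n_0+an)\mathbf e_j$ we attach $f_j(x)$, for $j\in[m]$. After truncating these functions to $[N]^{\ell+1}$, the first sum in Theorem~\ref{T:KKL}, divided by $N^{\ell+1}$, tends to \eqref{E:linearize} as $N\to\infty$.

Let $b$ be the leading coefficient of $p_m(n_0+an)$. The difference between $p_m(n_0+an)\mathbf e_m$ and any other polynomial in the list has degree $d_m$. Its leading coefficient is $b\,\mathbf e_m$, up to a multiple of $\mathbf e_{\ell+1}$ when $d_m=1$. Since $f_m$ does not depend on $z$, applying Theorem~\ref{T:KKL} and letting $N\to\infty$ shows that $U(f_m;H,\ldots,H)$ is large, where $H:=b\cdot\{-L^{d_m},\ldots,L^{d_m}\}$ is repeated a bounded number $s$ of times. For a suitable bounded $k$ we have $b\mid Q^k$ and $M^{d_m}/Q^k\leq L^{d_m}/Q$. By Lemma~\ref{L:Box}$(i)$, $U_{s,k}(f_m)$ is large.

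Finally, $\norm F_2$ is large by \eqref{E:linearize}, and $\norm F_2^2\leq\Lambda_m(Y,I;f_1,\ldots,f_{m-1},\overline F;\phi)$. So the same argument applies to $\overline F$ in place of $f_m$, and $U_{s,k}(\overline F)=U_{s,k}(F)$.
\end{proof}

\subsection{Step 2} (Degree lowering)
\begin{lemma}\label{L:Lowering}
Assume $(P_{m-1})$. Let $F$ be as in \eqref{E:dual}, with $I$ of bounded level. If $U_{s,k}(F)$ is large for some bounded $s\geq2$ and $k$, then $U_{s-1,k'}(F)$ is large for some bounded $k'$.
\end{lemma}
\begin{proof}
Let $r:=s-2$. The variables $h,h',h''$ range over $H(k)^r$. By \eqref{E:recursion} there is $h^*\in H(k)^r$ such that $\E_hU_{2,k}(\Delta_{h,h^*}F)$ is large. We have $\Delta_{h,h^*}F=T^{|h|}F\cdot b_h$ for a family $(b_h)$ of lower order. By Lemma~\ref{L:Box}$(iv)$, there are a large $\eta$, sets $\Omega_h\in\CB_m(Q^{k+1})$ with $\E_h\mu(\Omega_h)\geq\eta$, and $\CB_m(Q^{k+1})$-measurable functions $\theta_h\colon X_M\to\T$, such that
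\begin{equation}\label{E:correlation}
\big|\Pi_{m,k+1}\big(T^{|h|}F\cdot b_h\cdot e(\theta_hx_m)\big)\big|\geq\eta\quad\text{on }\Omega_h.
\end{equation}
Hence there are $\CB_m(Q^{k+1})$-measurable functions $u_h$ with $|u_h|=\one_{\Omega_h}$ such that $\chi_h:=u_h\,e(\theta_hx_m)$ satisfies
$$
\E_h\int T^{|h|}F\cdot\chi_h\cdot b_h\,d\mu\geq\eta^2.
$$
We insert the definition of $F$, apply \eqref{E:GCS} on the space $I\times X_M$, and compose with $T^{p_m(n)}$. This gives
\begin{equation}\label{E:interchange}
\E_{h,h'}\Big|\E_{n\in I}\int\Delta_{h,h'}G_n\cdot T^{p_m(n)}\chi_{h,h'}\,d\mu\Big|\geq\eta_1:=\eta^{2^{r+1}},
\end{equation}
where $\chi_{h,h'}:=\prod_\omega\CC^{|\omega|}\chi_{h^\omega}$. The function $\chi_{h,h'}$ is $1$-bounded and vanishes outside $\Omega_h$. On each atom of $\CB_m(Q^{k+1})$ it is a constant multiple of $e(\theta_{h,h'}x_m)$, where
$$
\theta_{h,h'}:=\sum_{\omega\in\{0,1\}^r}(-1)^{|\omega|}\theta_{h^\omega}.
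$$

We show next that $\theta_{h,h'}$ is often major. By Lemma~\ref{L:Split} and the pigeonhole principle, \eqref{E:interchange} also holds for a progression $I'$ of bounded level on which the differences of $p_m$ are $(m,k+1)$-short. Fix $n_1\in I'$ and put $S:=T^{p_m(n_1)}$. By (F1), outside a set of measure $2/Q$ we have
$$
T^{p_m(n)}\chi_{h,h'}=S\chi_{h,h'}\cdot e\big((p_m(n)-p_m(n_1))\,S\theta_{h,h'}\big),\qquad n\in I'.
$$
Moreover, $\Delta_{h,h'}G_n$ has the same form as $G_n$, with $\Delta_{h,h'}f_j$ in place of $f_j$ and with another tuple of phases $\phi^{h,h'}$. Therefore
$$
\E_{h,h'}\Lambda_{m-1}\big(S^{-1}\Omega_h,I';\Delta_{h,h'}f_1,\ldots,\Delta_{h,h'}f_{m-1};(S\theta_{h,h'},\phi^{h,h'})\big)\geq\eta_1/2.
$$
By $(P_{m-1})$, there is a bounded $k_1\geq k+1$ such that, for all $h,h'$, the points at which $S\theta_{h,h'}$ is not $(m,k_1)$-major contribute less than $\eta_1/4$ to this integral. Since $S$ preserves $\mu$, we can fix $h'$ so that the sets
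$$
\Omega_h':=\{x\in\Omega_h\colon\theta_{h,h'}(x)\text{ is }(m,k_1)\text{-major}\}\in\CB_m(Q^{k+1})
$$
satisfy $\E_h\mu(\Omega_h')\geq\eta_1/4$.

We return to \eqref{E:correlation}. With $h'$ fixed, $\theta_h-\theta_{h,h'}$ is a sum of terms each of which is independent of some $h_i$. So the family
$$
b_h':=b_h\cdot e\big((\theta_h-\theta_{h,h'})x_m\big)
$$
is of lower order. By (F2), the function $e(\theta_{h,h'}x_m)$ is constant up to $O(1/Q)$ on each atom of $\CB_m(Q^{k_1+1})$ inside $\Omega_h'$. Integrating \eqref{E:correlation} over $\Omega_h'$ and using the triangle inequality, we get
$$
\E_h\big\Vert\Pi_{m,k_1+1}(T^{|h|}F\cdot b_h')\big\Vert_1\geq\eta\eta_1/4-O(1/Q).
$$
Hence $\E_h\Vert\Pi_{m,k_1+1}(T^{|h|}F\cdot b_h')\Vert_2^2$ is large. This is the average of
$$
F(T^{|h|}x)\,\overline{F(T^{|h|}x')}\;b_h'(x)\,\overline{b_h'(x')}
$$
over $h$ and over the pairs $(x,x')$ that lie in a common atom of $\CB_m(Q^{k_1+1})$. Applying \eqref{E:GCS} on the space of such pairs, we find that
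$$
\E_{h,h''}\norm{\Pi_{m,k_1+1}\Delta_{h,h''}F}_2^2
$$
is large. By Lemma~\ref{L:Box}$(ii)$ and \eqref{E:recursion}, so is the box average of $F$ along $r$ copies of $H(k)$ and one copy of $H(k_1+2)$. Lemma~\ref{L:Box}$(i)$ gives the conclusion with $k':=k_1+2$.
\end{proof}

\subsection{Step 3} (Removing a function)
Assume $(P_{m-1})$ and the hypothesis of $(R_m)$. We apply Lemma~\ref{L:Seminorm}, then Lemma~\ref{L:Lowering} repeatedly until $s=1$, and then Lemma~\ref{L:Box}$(iii)$. We obtain a bounded $k$ such that $u:=\Pi_{m,k}\overline F$ has large $L^2$ norm. Thus
$$
\E_{n\in I}\int G_n\cdot T^{p_m(n)}u\,d\mu=\int Fu\,d\mu=\norm u_2^2
$$
is large. By Lemma~\ref{L:Split}, the left side remains large in modulus for some progression $I'$ of bounded level on which the differences of $p_m$ are $(m,k)$-short. By (F1), outside a set of measure $2/Q$ the function $T^{p_m(n)}u$ does not depend on $n\in I'$. Hence $\int|\E_{n\in I'}G_n|\,d\mu$ is large. Since $f_0$ is supported on $Y$, this proves $(R_m)$.

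\subsection{Step 4} (Proof of Proposition~\ref{P:Characteristic})
We prove the following claim by downward induction on $i\in[\ell]$: if $I$ has bounded level, $f_i,\ldots,f_\ell$ are $1$-bounded, and
\begin{equation}\label{E:tail}
\Big\Vert\E_{n\in I}\prod_{j=i}^\ell T_j^{p_j(n)}f_j\Big\Vert_1\geq\eta
\end{equation}
with $\eta$ large, then there is a bounded $k$ such that $\Pi_{j,k}f_j\neq0$ for all $j\geq i$.

Consider first $j=i$. We apply $(R_\ell),\ldots,(R_{i+1})$ with $Y=X_M$, zero phases, and $f_1=\cdots=f_{i-1}=1$. This gives $I'$ of bounded level such that
$$
\big\Vert\E_{n\in I'}T_i^{p_i(n)}f_i\big\Vert_2^2=\int_\T|\E_{n\in I'}e(\theta p_i(n))|^2\,d\sigma(\theta)
$$
is large, where $\sigma$ is the spectral measure of $f_i$ with respect to $T_i$. By Lemma~\ref{L:Weyl}, for some bounded $k$ the $(i,k)$-major points have large $\sigma$-measure. Taking box averages with respect to $T_i$ and using (F2), we see that
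$$
U_{1,k+1}(f_i)=\int_\T|\E_{v\in H(k+1)}e(v\theta)|^2\,d\sigma(\theta)
$$
is large. By Lemma~\ref{L:Box}$(iii)$, $\Pi_{i,k+2}f_i\neq0$.

Now consider $j>i$. Let $k$ be the integer that the case just treated provides for $\eta/4$. If $f_i$ is replaced by $(f_i-\Pi_{i,k}f_i)/2$, the norm in \eqref{E:tail} is less than $\eta/4$. So if $f_i$ is replaced by $\Pi_{i,k}f_i$, the norm is at least $\eta/2$. As in Step~3, after passing to a subprogression of bounded level, the factor $T_i^{p_i(n)}\Pi_{i,k}f_i$ is independent of $n$ outside a set of measure $2/Q$, and it can be discarded. The claim for $i+1$ now applies, and the induction is complete.

Let $B$ be the integer that the claim provides for $i=1$, level $4$, and $\eta=\delta/(2\ell)$. The difference in Proposition~\ref{P:Characteristic} telescopes into $\ell$ averages, the $j$-th of which contains $f_j-\Pi_{j,B}f_j$ and otherwise $1$-bounded functions. By the claim, each has $L^1$ norm less than $\delta/\ell$. This proves Proposition~\ref{P:Characteristic}.

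\section{Proof of the upper bounds}\label{S:Upper}

\subsection{Proof of Theorem~\ref{T:Main}}
Let $\kappa$ be as in Proposition~\ref{P:Filtrations}, and let $B$ and $C_0\geq4$ be as in Proposition~\ref{P:Characteristic}. Put
$$
\delta:=\frac\eps{4\ell+2},\qquad J:=\lceil\kappa^{-1}\log(1/\delta)\rceil,\qquad q_0:=\lceil\delta^{-C_0}\rceil!,\qquad q_{t+1}:=q_t^{B+1}.
$$
Then $(1-\kappa)^J\leq\delta$ and
$$
\log q_J=(B+1)^J\log q_0\leq\eps^{-O(1)}.
$$
Choose $C$ so that $q_J^{C_0+1}\leq\exp(\eps^{-C})$. Given $N\geq\exp(\eps^{-C})$, let $M$ be the greatest power of $q_J$ that does not exceed $N$. Then \eqref{E:standing} holds with $Q=q_t$, for each $t\leq J$.

For $t<J$ choose a common root $n_t$ of the polynomials modulo $q_t$, and let
$$
I_t:=\{n\in[M/q_t^3]\colon n\equiv n_t\!\!\pmod{q_t}\}.
$$
With respect to $Q=q_t$, this progression has level $4$, and $p_j(n)$ is $(j,1)$-short for $n\in I_t$. We define
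$$
w:=\frac1{1-(1-\kappa)^J}\sum_{t=0}^{J-1}\kappa(1-\kappa)^t\,\frac{\one_{I_t}}{|I_t|}.
$$
This is a probability measure on $[N]$, and $w(n)\leq q_J^4/M\leq q_J^5/N\leq\exp(\eps^{-C})/N$.

We first treat a function $f\colon X_M\to[0,1]$. Let $\CB_{j,t}:=\CB_j(q_t)$ and $F_{j,t}':=\E(f|\CB_j(q_t^B))$. Proposition~\ref{P:Characteristic} with $Q=q_t$ gives
\begin{equation}\label{E:replace}
\E_{n\in I_t}\int f\prod_jT_j^{p_j(n)}f\,d\mu\geq\E_{n\in I_t}\int f\prod_jT_j^{p_j(n)}F_{j,t}'\,d\mu-\delta.
\end{equation}
The atoms of $\CB_{j,t}$ are progressions with common difference $q_t$. For $n\in I_t$, let $S$ be the permutation of $X_M$ that rotates each of them cyclically by $p_j(n)/q_t$ places, and let
$$
h_{j,t,n}:=\E(SF_{j,t}'|\CB_{j,t+1}).
$$
Since $S$ preserves every atom of $\CB_{j,t}$, the first condition in \eqref{E:h} holds. The second follows from two applications of Jensen's inequality:
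$$
\E\big(\sqrt{h_{j,t,n}}\,\big|\CB_{j,t}\big)\geq\E\Big(S\sqrt{F_{j,t}'}\,\Big|\CB_{j,t}\Big)=\E\Big(\sqrt{F_{j,t}'}\,\Big|\CB_{j,t}\Big)\geq\E\big(\sqrt{F_{j,t+1}}\,\big|\CB_{j,t}\big).
$$

By (F1), $S=T_j^{p_j(n)}$ outside a set of measure $2/q_t$. Also, $T_j^{p_j(n)}F_{j,t}'$ depends on $x_j$ only through its residue modulo $q_t^B$ and through the interval of length $M^{d_j}/q_t^B$ that contains $x_j+p_j(n)$. The intervals that define $\CB_{j,t+1}$ are $q_t$ times shorter. So this function is constant on all but a proportion $1/q_t$ of the atoms of $\CB_{j,t+1}$. Hence
\begin{equation}\label{E:approx}
\big\Vert h_{j,t,n}-T_j^{p_j(n)}F_{j,t}'\big\Vert_1\leq3/q_t\leq3\delta.
\end{equation}
We apply Proposition~\ref{P:Filtrations} for every choice of one element from each $I_t$, and average over these choices. Together with \eqref{E:replace} and \eqref{E:approx} this gives
\begin{equation}\label{E:finite}
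\sum_nw(n)\int f\prod_jT_j^{p_j(n)}f\,d\mu\geq\Big(\int f\,d\mu\Big)^{\ell+1}-(3\ell+2)\delta.
\end{equation}

Now let $f\colon X\to[0,1]$ be defined on an arbitrary system. For $y\in X$ we apply \eqref{E:finite} to the function $x\mapsto f(T_1^{x_1}\cdots T_\ell^{x_\ell}y)$ on $X_M$, and we integrate over $y$. For $n$ in the support of $w$ we have $|p_j(n)|\leq\delta M^{d_j}$. So for all but a proportion $\ell\delta$ of the points $x$, every $x_j+p_j(n)$ lies in $[0,M^{d_j})$, and each such $x$ contributes exactly $\int f\prod_jT_j^{p_j(n)}f\,d\mu$. On the right side we use Jensen's inequality. The total error is at most $(4\ell+2)\delta=\eps$, and Theorem~\ref{T:Main} follows.

\subsection{Proof of Corollary~\ref{C:Ergodic}}
We may assume that $\mu(A)^{\ell+1}\geq\eps$. Apply Theorem~\ref{T:Main} to $\one_A$ with $\eps/2$ in place of $\eps$. All the integrals are at most $1$, so the integers that satisfy \eqref{E:Khintchine} have $w$-measure at least $\eps/2$. The upper bound on $w$ gives the result, after increasing $C$.

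\subsection{Proof of Corollary~\ref{C:Popular}}
View $A\subset[N]^D$ as a subset of $(\Z/N\Z)^D$, and let $T_j$ be translation by $v_j$. Only boundedly many $n$ are degenerate. So Corollary~\ref{C:Ergodic} gives a nondegenerate $n\leq\exp(\eps^{-C_1})$ that satisfies \eqref{E:Khintchine} with $\eps/2$ in place of $\eps$, for some constant $C_1$. The proportion of $x$ for which \eqref{E:pattern} wraps around is $O(n^{d_\ell}/N)$. This is at most $\eps/2$ once $N\geq\exp(\eps^{-C})$ with $C$ big enough, and then $n$ is $\eps$-popular. For the density bound, take $\eps:=\alpha^{\ell+1}/4$, where $\alpha$ is the density of $A$.

\section{Proof of the lower bounds}\label{S:Lower}

\subsection{Stationary random sets}
Let $(g(u))_{u\in\Z}$ be a stationary process with values in $[-1,1]$ and mean zero. Given $g$, put each $u\in\Z$ in a set $\CA$ independently with probability $(1+g(u))/2$. The law of $\CA$ is a shift invariant measure on $\{0,1\}^\Z$, and the event $\{0\in\CA\}$ has measure $1/2$. For a finite set $U\subset\Z$,
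$$
\mathbb P(U\subset\CA)=2^{-|U|}(1+\rho(U)),\qquad\rho(U):=\sum_{\emptyset\neq V\subset U}\E\prod_{u\in V}g(u).
$$
If one of several processes is selected at random, then $\rho$ is the corresponding convex combination. For $S\subset\{0,\ldots,\ell\}$ we write $U_S(n):=\{p_j(n)\colon j\in S\}$.

\begin{lemma}\label{L:Process}
Let $\ell\geq2$. There is $c>0$ such that for all small $\eps>0$ there is a process as above with the following property. For every nondegenerate $n$ with $|n|\leq\exp(c/\eps)$, we have $\rho(U_S(n))\leq\eps/(2\ell)$ for all $S$, and $\rho(U_S(n))\leq-\eps$ if $S\supset\{0,1,2\}$.
\end{lemma}
\begin{proof}
Let $\mathcal P$ be the set of non-trivial linear combinations of $p_1,\ldots,p_\ell$ with coefficients in $\{0,\pm1\}$. These are non-zero polynomials, so the set $\mathcal E$ of their integer roots is finite. It contains all degenerate $n$.

\emph{A process for each prime.} Let $r$ be a sufficiently big prime. Choose $\theta_1,\theta_2$ independently and uniformly from $r^{-1}\Z/\Z$, and put $\theta_0:=-\theta_1-\theta_2$. Let $K(\theta):=0$ if $\theta_1=\theta_2=0$, and otherwise let
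$$
K(\theta):=\E_{a\in[r]}\,e(\theta_1p_1(a)+\theta_2p_2(a)).
$$
By Weil's bound, $|K(\theta)|\leq d_2/\sqrt r$. Given $\theta$, choose $(\zeta_0,\zeta_1,\zeta_2)\in\T^3$ with density
$$
1-\frac{\sqrt r}{d_2}\operatorname{Re}\big(K(\theta)\,e(\zeta_0+\zeta_1+\zeta_2)\big),
$$
and let $g(u):=\frac13\sum_{i=0}^2\cos(2\pi(\theta_iu+\zeta_i))$. The density is invariant under $\zeta_i\mapsto\zeta_i+\theta_i$, so $g$ is stationary. Each $\zeta_i$ is uniform given $\theta$, so $g$ has mean zero.

Let $n\notin\mathcal E$ and $\emptyset\neq V\subset U_S(n)$. Expanding the cosines, we write $6^{|V|}\,\E\prod_{u\in V}g(u)$ as a sum, over the partitions $V=V_0\cup V_1\cup V_2$ and the signs $\sigma\colon V\to\{\pm1\}$, of the terms
$$
\E\,e\Big(\sum_{i=0}^2(L_i\theta_i+m_i\zeta_i)\Big),\qquad L_i:=\sum_{u\in V_i}\sigma(u)u,\quad m_i:=\sum_{u\in V_i}\sigma(u).
$$
Such a term vanishes unless $(m_0,m_1,m_2)$ is $(0,0,0)$ or $\pm(1,1,1)$.

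In the first case the term is $1$ if $L_0\equiv L_1\equiv L_2\pmod r$, and $0$ otherwise. Some $V_i$ has at least two elements, so it contains $p_j(n)$ for some $j\geq1$. Thus the congruences force $r\mid P(n)$ for some $P\in\mathcal P$.

For $(1,1,1)$ the term equals
$$
-\frac{\sqrt r}{2d_2}\Big(\frac{\#\{a\in[r]\colon p_1(a)\equiv L_1-L_0,\ p_2(a)\equiv L_2-L_0\!\!\pmod r\}}r-\frac1{r^2}\Big),
$$
and the terms with $-(1,1,1)$ are the conjugates of these. Each of them is at most $r^{-3/2}$. If $V_i=\{p_i(n)\}$ for $i=0,1,2$ and $\sigma=1$, then $a\equiv n$ is counted, and the term is at most $-1/(4d_2\sqrt r)$.

Now select $r$ uniformly among the primes in $(R,2R]$, with $R$ big. If $|n|\leq N$, where $N\geq2$, the proportion of these primes that divide some $P(n)$ is $O(R^{-1}\log N)$. So there are constants $C_1,\gamma>0$ such that the resulting process satisfies
\begin{equation}\label{E:rho1}
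\rho_1(U_S(n))\leq C_1\frac{\log N}R-\frac\gamma{\sqrt R}\,\one_{S\supset\{0,1,2\}},\qquad|n|\leq N,\ n\notin\mathcal E.
\end{equation}

\emph{A process for the exceptional integers.} Let $W\in\N$ bound all $|p_i(n)-p_j(n)|$ with $n\in\mathcal E$. Choose $\theta\in\T$ with density $1-\E_{k\in[W]}\cos(2\pi k\theta)$, and independently choose $\zeta\in\T$ uniformly. Let $g(u):=\eta\cos(2\pi(\theta u+\zeta))$, where $\eta>0$ is a small constant. Then
$$
\E\prod_{u\in V}g(u)=(\eta/2)^{|V|}\sum_{\sigma\colon\sum_u\sigma(u)=0}\E\,e\Big(\theta\sum_{u\in V}\sigma(u)u\Big),
$$
and $\E\,e(k\theta)$ equals $-1/(2W)$ for $1\leq|k|\leq W$ and $0$ for $|k|>W$. For $n\notin\mathcal E$ the frequency $k=0$ does not occur, so $\rho_2(U_S(n))\leq0$. For nondegenerate $n\in\mathcal E$ and $|S|\geq2$ we have
$$
\rho_2(U_S(n))\leq-\frac{\eta^2}{4W}+O(\eta^4)\leq-\frac{\eta^2}{8W}.
$$

\emph{The mixture.} We use the first process with probability $\tau$ and the second with probability $1-\tau$. Always $\rho_1\leq2^{\ell+1}$. So if $\tau>0$ is a small constant, then $\rho(U_S(n))$ is at most a negative constant for nondegenerate $n\in\mathcal E$ and $|S|\geq2$. For $|S|\leq1$ it is zero. For $n\notin\mathcal E$ the lemma follows from \eqref{E:rho1}, on defining $R$ and $N$ by $\eps=\tau\gamma/(2\sqrt R)$ and $C_1\log N=\gamma\sqrt R/(4\ell)$.
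\end{proof}

\subsection{Proof of Theorem~\ref{T:Lower}}
Part $(i)$ is the case $S=\{0,\ldots,\ell\}$ of Lemma~\ref{L:Process}, after multiplying $\eps$ by a constant.

For Part $(ii)$, put $v_0:=0$. The directions of the non-zero vectors $\pm(p_i(n)v_i-p_j(n)v_j)$, with $0\leq i<j\leq\ell$ and $n\in\Z$, accumulate only at the directions of $\pm v_1,\ldots,\pm v_\ell$, which are among them. So they form a countable compact set, and the real linear forms that vanish on none of them form a non-empty open cone. Let $\xi\colon\Z^D\to\Z$ be a form in this cone. The polynomials $\xi(v_j)p_j$ have degrees $d_j$, and every $n$ that is nondegenerate for \eqref{E:pattern} is nondegenerate for them. We apply Lemma~\ref{L:Process} to these polynomials, and take independent copies $\CA_i$, $i\in\Z$, of the resulting random set.

Let $N:=\lfloor\exp(c/\eps)\rfloor$ and $\beta:=1/(2d_\ell)$. The configuration fits in $[N]^D$ only if $n=O(N^{2\beta})$, and we consider only such $n$. There is a non-zero linear form $\xi'\colon\Z^D\to\Z$ with
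$$
\xi'(v_j)p_j(n)=O(N^{1-2\beta}),\qquad j=1,2.
$$
Indeed, any form works if $\ell\geq3$, and if $\ell=2$ and $D\geq2$ we take one with $\xi'(v_2)=0$. Cut $[N]^D$ into slabs according to the value of $i(x):=\lfloor\xi'(x)/N^{1-\beta}\rfloor$, and let
$$
A:=\{x\in[N]^D\colon\xi(x)\in\CA_{i(x)}\}.
$$

Fix a nondegenerate $n$. For all but a proportion $O(N^{-\beta})$ of the points $x$, the first three points of \eqref{E:pattern} have the same value of $i(\cdot)$. Different slabs are independent, so for such $x$ the whole configuration lies in $A$ with probability at most
$$
2^{-\ell-1}(1-\eps)\big(1+\eps/(2\ell)\big)^\ell\leq2^{-\ell-1}(1-\eps/3).
$$
There are $O(N^\beta)$ slabs. Changing one $\CA_i$ changes $|A|$, and the number of configurations with parameter $n$, by $O(N^{D-\beta})$. By McDiarmid's inequality, each of these numbers differs from its mean by more than $\eps^2N^D$ with probability at most $2\exp(-c'\eps^4N^\beta)$, for a constant $c'>0$. A union bound over $n$ gives a set $A$ of density $1/2+O(\eps^2)$ in which every nondegenerate $n$ occurs at most
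$$
\big(2^{-\ell-1}(1-\eps/3)+O(\eps^2)\big)N^D
$$
times. For small $\eps$, no such $n$ is $2^{-\ell-3}\eps$-popular. Hence $N(2^{-\ell-3}\eps)>N$, which proves Part $(ii)$.

\subsection{Proof of Theorem~\ref{T:Exponent}}
We use one process for each $5$-adic scale, with geometrically increasing weights, in the spirit of the multiscale constructions in \cite{FP21,FPZ23}. Let $n\neq0$ have $5$-adic valuation $\nu$, and let
$$
(u_0,u_1,u_2):=(0,n,2n+n^d),\qquad U:=\{u_0,u_1,u_2\}.
$$
Since $n^{d-1}$ is $0$ or $1$ modulo $5$, the three differences $u_i-u_j$ all have valuation $\nu$. Below, $\zeta$ is uniform in $\T$ and independent of $\theta$.

For the process $g_0$, take $\theta$ uniform in $\{1/5,\ldots,4/5\}$ and $g_0(u):=\cos(2\pi(\theta u+\zeta))$. If $\nu=0$, then $\rho_0(U)=-3/8$. For $i\geq1$, take $\theta$ uniform in $5^{-d^i}\Z/\Z$ and
$$
g_i(u):=\tfrac12\cos(2\pi(\theta u+\zeta))-\tfrac12\cos(4\pi(\theta u+\zeta)).
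$$
If $\nu<d^i$, the pair correlations vanish, and expanding the triple correlation gives
$$
\rho_i(U)=-\frac1{32}\,\#\big\{j\in\{0,1,2\}\colon5^{d^i}\mid u_0+u_1+u_2-3u_j\big\}\leq0.
$$
For $j=1$ the integer in question is $n^d$. So $\rho_i(U)\leq-1/32$ when $d^{i-1}\leq\nu<d^i$. In all cases $\rho_i(U)\leq7$.

Select $i\in\{0,\ldots,J\}$ with probability $\tau_i$ proportional to $1000^i$, so that $\tau_0\geq1000^{-J}/2$. Suppose that $1\leq|n|<5^{d^J}$, and let $i\leq J$ be the least index with $\nu<d^i$. Then
$$
\rho(U)\leq-\frac{\tau_i}{32}+7\sum_{i'<i}\tau_{i'}\leq-\frac{\tau_i}{50}\leq-\frac{1000^{-J}}{100}.
$$
Thus \eqref{E:Khintchine} fails for all these $n$ as long as $\eps<1000^{-J}/800$. For small $\eps$ we can take $J\geq c\log(1/\eps)$ with an absolute constant $c>0$, and then $d^J\geq\eps^{-c\log d}$. This proves Theorem~\ref{T:Exponent}.

\begin{thebibliography}{99}

\bibitem{BL96} V.~Bergelson, A.~Leibman. Polynomial extensions of van der Waerden's and Szemer\'edi's theorems. \emph{J. Amer. Math. Soc.} \textbf{9} (1996), 725--753.

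\bibitem{Ch11} Q.~Chu. Multiple recurrence for two commuting transformations. \emph{Ergodic Theory Dynam. Systems} \textbf{31} (2011).

\bibitem{CFH11} Q.~Chu, N.~Frantzikinakis, B.~Host. Ergodic averages of commuting transformations with distinct degree polynomial iterates. \emph{Proc. Lond. Math. Soc.} \textbf{102} (2011).

\bibitem{FP21} J.~Fox, H.~T.~Pham. Popular progression differences in vector spaces. \emph{Int. Math. Res. Not.} (2021).

\bibitem{FPZ23} J.~Fox, H.~T.~Pham, Y.~Zhao. Tower-type bounds for Roth's theorem with popular differences. \emph{J. Eur. Math. Soc.} \textbf{25} (2023).

\bibitem{Fr23} N.~Frantzikinakis. Joint ergodicity of sequences. \emph{Adv. Math.} \textbf{417} (2023).

\bibitem{FKr06} N.~Frantzikinakis, B.~Kra. Ergodic averages for independent polynomials and applications. \emph{J. London Math. Soc.} \textbf{74} (2006).

\bibitem{FKu25} N.~Frantzikinakis, B.~Kuca. Joint ergodicity for commuting transformations and applications to multiple recurrence. \emph{Invent. Math.} \textbf{239} (2025).

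\bibitem{GMZ26} J.~Guo, C.~Miao, G.~Zhan. A multidimensional Szemer\'edi theorem in integers. arXiv:2605.06360.

\bibitem{KMPWW} D.~Kosz, M.~Mirek, S.~Peluse, R.~Wan, J.~Wright. The multilinear circle method and a question of Bergelson. arXiv:2411.09478.

\bibitem{KKL} N.~Kravitz, B.~Kuca, J.~Leng. Quantitative concatenation for polynomial box norms. \emph{Adv. Math.}; numbering as in arXiv:2407.08636.

\bibitem{Ku24} B.~Kuca. Multidimensional polynomial Szemer\'edi theorem in finite fields for polynomials of distinct degrees. arXiv:2103.12606.

\bibitem{LM13} N.~Lyall, \'A.~Magyar. Optimal polynomial recurrence. \emph{Canad. J. Math.} \textbf{65} (2013).

\bibitem{OAI26} OpenAI. A power saving for intersective polynomial differences with an exponent depending only on the degree. Preprint, 2026, \url{https://github.com/openai/math}.

\bibitem{Pe19} S.~Peluse. On the polynomial Szemer\'edi theorem in finite fields. \emph{Duke Math. J.} \textbf{168} (2019).

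\bibitem{Pe20} S.~Peluse. Bounds for sets with no polynomial progressions. \emph{Forum Math. Pi} \textbf{8} (2020).

\bibitem{PP24} S.~Peluse, S.~Prendiville. Quantitative bounds in the nonlinear Roth theorem. \emph{Invent. Math.} \textbf{238} (2024).

\bibitem{PPS24} S.~Peluse, S.~Prendiville, X.~Shao. Bounds in a popular multidimensional nonlinear Roth theorem. \emph{J. London Math. Soc.} \textbf{110} (2024); arXiv:2407.08338.

\bibitem{SW25} X.~Shao, M.~Wang. Quantitative bounds in a popular polynomial Szemer\'edi theorem. arXiv:2505.16822.

\bibitem{Ta12} T.~Tao. \emph{Higher order Fourier analysis}. Graduate Studies in Mathematics \textbf{142}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
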